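\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\newcommand{\s}{\sigma}
\newcommand{\sB}{{}^{2}\!B}
\newcommand{\M}{\mathcal M}
\newcommand{\Sy}{\mathcal S}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dis}{\mathfrak d}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Sym}{\operatorname{Sym}}

\title{Secondary braid groups are link invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the secondary braid group of a positive braid depends only on the link obtained by closing the braid. The group is identified with the Hurwitz stabiliser of the braid word modulo squares and cubes, and with the fundamental group of the space of symplectic surfaces bounded by the link.
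\end{abstract}

\maketitle

\section{Introduction}

Baader and L\"onne~\cite{BL} attach to every positive braid $\beta$ a finitely presented group $\sB(\beta)$, the \emph{secondary braid group}. They show that conjugate braids have isomorphic groups when both contain a half twist, and they leave open whether the group is a link invariant. The purpose of this article is to prove that it is. Definitions follow the statements.

\begin{theorem}
Let $\alpha$ and $\beta$ be positive braids, on any numbers of strands. If their closures are isotopic as oriented links, then $\sB(\alpha)\cong\sB(\beta)$.
\end{theorem}

The reason is that the group has a description without generators and relations. For a transverse link $\Lambda$ in the standard contact $3$-sphere, let $\Sy(\Lambda)$ be the space of properly embedded symplectic surfaces in $\C^2$ that agree with the cone over $\Lambda$ outside a compact set. For a positive word $W$, let $M(W)$ be its stabiliser under the Hurwitz action, modulo the squares and cubes of Definition~1.

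\begin{theorem}
Let $W$ be a positive word representing the braid $\beta$, with transverse closure $\hat\beta$. Then $\Sy(\hat\beta)$ is connected, and
\[
\sB(\beta)\;\cong\;M(W)\;\cong\;\pi_1\Sy(\hat\beta).
\]
The first isomorphism takes each brick to the half twist exchanging its two letters.
\end{theorem}

The braid group is the group of motions of points in the plane. By Theorem~2, secondary braid groups are groups of motions of surfaces in $4$-space. Configuration spaces of surfaces were proposed by Dolgachev and Libgober~\cite{DL}. L\"onne~\cite{L} computed the part of the Hurwitz stabiliser of a torus braid that comes from holomorphic families. We obtain the whole stabiliser, for all positive words.

\begin{corollary}
The Hurwitz stabiliser of a positive word is generated by the half twists of its bricks and by conjugates of the squares and cubes of Definition~1.
\end{corollary}

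\begin{corollary}
Let $\beta$ be any positive braid whose closure is the torus link $T(p,q)$, with $p,q\geq2$. Then $\sB(\beta)$ and $\pi_1\Sy(\hat\beta)$ are isomorphic to the fundamental group of the discriminant complement of $x^p+y^q$.
\end{corollary}

We do not treat the discriminants of other singularities. Two earlier invariance results are close to Theorem~1. Grant and Marsh~\cite{GrM} proved mutation invariance of similar presentations in types ADE. Ferretti~\cite{F} studied the image of $\sB(\beta)$ in the mapping class group of the fibre surface, and identified it for most positive braid knots with a framed mapping class group.

Our proof uses the continuity method of Gromov~\cite{Gr}, as developed for symplectic surfaces by Siebert and Tian~\cite{ST}. One step, Proposition~\ref{unique}, shows that positive braids have a single Hurwitz class of factorisations. For the full twist this is a question of Kharlamov and Kulikov~\cite{KK}, the braid form of the symplectic isotopy problem, which \cite{ST} settles up to degree~$17$. Here that step is auxiliary, and the subject is the fundamental group. Our boundary conditions resemble those of Lipshitz~\cite{Li}, and Lemma~\ref{energy} is a uniform version of automatic transversality~\cite{HLS}.

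Section~2 contains examples. Sections~3 and~4 relate $M(W)$ to braided and to symplectic surfaces. Sections~5 and~6 show that, if $W$ contains a square $\s_i\s_i$, then any two-parameter family of surfaces can be deformed until every member has a branch point next to that square. Section~7 deduces Theorem~2 by induction.

\medskip

We now recall the group. A \emph{brick} of a positive word $W$ is a pair of consecutive occurrences of a letter $\s_i$; it lies in column $i$. Two bricks are \emph{linked} if they share a letter, or if they lie in adjacent columns and their letters alternate. The group $\sB(W)$ has one generator for each brick. Linked bricks satisfy the braid relation, and other pairs commute. In addition there is a cycle relation for each bounded region of the plane graph of linked pairs. We use only three properties. The first two are immediate from the definition, and the third is proved in \cite[Sections~4 and~5]{BL}.

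\begin{enumerate}
\item[(P1)] If no letter is repeated in $W$, then $\sB(W)$ is trivial.
\item[(P2)] The group $\sB(V\s_i\s_i)$ arises from $\sB(V\s_i)$ by adjoining the last brick $s$. It commutes with all bricks of $V$. It satisfies the braid relation with the last brick $s'$ of column $i$ in $V\s_i$, if there is one.
\item[(P3)] The following moves induce isomorphisms. Here $s_1,\dots,s_k$ are the bricks of column $i$ before the move, and bricks not mentioned are retained.
\begin{itemize}
\item The exchange of two commuting letters.
\item The move $V\s_i\to\s_iV$. The new first brick of column $i$ is $s_k\cdots s_2s_1s_2^{-1}\cdots s_k^{-1}$.
\item The move $V\s_i\s_{i+1}\s_i\to V\s_{i+1}\s_i\s_{i+1}$. The new last brick of column $i+1$ is $s_k$. If $k\ge2$, the new last brick of column $i$ is $s_ks_{k-1}s_k^{-1}$.
\end{itemize}
\end{enumerate}

A \emph{factorisation} of $\alpha\in B_n$ is a tuple $F=(f_1,\dots,f_N)$ of conjugates of $\s_1$ with product $\alpha$. We view it as the monodromy around the points $1,\dots,N\in\C$, with base point in the lower half-plane. Motions of these points give the Hurwitz action of $B_N$, whose standard generators we call $t_k$.

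\begin{definition}
The groupoid $\M(\alpha)$ has the factorisations of $\alpha$ as objects. Its morphisms are the braids carrying one factorisation to another, modulo two kinds of relations:
\begin{itemize}
\item $t_k^2=1$ at every $F$ for which $(f_k,f_{k+1})$ is conjugate to $(\s_1,\s_3)$;
\item $t_k^3=1$ at every $F$ for which $(f_k,f_{k+1})$ is conjugate to $(\s_1,\s_2)$.
\end{itemize}
A positive word $W$ is an object, and $M(W)$ is its automorphism group.
\end{definition}

Let $a_{kl}$ be the half twist along an arc from $k$ to $l$ in the lower half-plane. We fix the order of composition by $a_{km}=a_{lm}a_{kl}a_{lm}^{-1}$ for $k<l<m$. If $f_k=f_l$, then $a_{kl}$ fixes $F$. So every brick of $W$ defines an element of $M(W)$. We write $\iota_W$ for this assignment.

\begin{proof}[Proof of Theorem~1]
A positive braid splits into blocks, in each of which every generator occurs. The blocks close to fibred links, which are the split factors of the closure, and $\sB$ is the product of the groups of the blocks. So we may assume that there is one block. By Etnyre and Van Horn-Morris~\cite{EH}, such positive braids with isotopic closures have transversely isotopic closures. The homotopy type of $\Sy(\Lambda)$ is invariant under transverse isotopy (Section~4), so Theorem~2 applies.
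\end{proof}

\begin{proof}[Proof of the Corollaries]
The first restates the surjectivity of $\iota_W$. The second holds for $\sB((\s_1\cdots\s_{p-1})^q)$, $p\le q$, by \cite[Corollary~1]{BL}. Now apply Theorems~1 and~2.
\end{proof}

\section{Examples}

The word $\s_1^N$ is fixed by all of $B_N$, and no squares or cubes occur. Thus $M(\s_1^N)=B_N=\sB(\s_1^N)$. The word $\s_1\s_2$ has no bricks. Its stabiliser is generated by $t_1^3$, so $M(\s_1\s_2)$ is trivial, as it must be for an unknot.

The next example is a local model for a square. Let $w,d,\epsilon_1,\epsilon_2>0$. On the upper half-plane put
\begin{equation}\label{model}
H(\xi)=\frac{\epsilon_1}{\xi+d}+\frac{\epsilon_2}{\xi-d},\qquad
f=\pm\frac w\pi\arccos(iH).
\end{equation}
Since $\im H<0$, the function $f^2$ is holomorphic, and it vanishes at the two solutions of $H=-i$. Over the real axis the two values of $f$ lie on the lines $\re f=\pm w/2$. At $\xi=\pm d$ they exchange lines through $\pm i\infty$, each time by a positive crossing. So the graph of $f$ is a surface with boundary braid $\s_1^2$.

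For $\epsilon_1=\epsilon_2=\epsilon$ the branch points are $i(\epsilon\pm\sqrt{\epsilon^2-d^2})$. However large $\epsilon$ is, one of them stays close to the two crossings. The discriminant of the equation $H=-i$ is
\[
(\epsilon_1+\epsilon_2)^2-4d^2-4id(\epsilon_2-\epsilon_1).
\]
Hence a small loop around $(\epsilon_1,\epsilon_2)=(d,d)$ exchanges the branch points by a half twist. This is the brick of $\s_1^2$.

\section{Geometric interpretation of the bricks}

Let $D$ be the closed unit disc, and put $\delta_e=\s_1\cdots\s_{e-1}$. Following Rudolph~\cite{R}, a \emph{braided surface} with boundary $\alpha$ is a continuous map $a\colon D\to\Sym^n\C$ with the following properties. The $n$ points $y_k$ of $a(x)$ are distinct except over finitely many interior \emph{singular values} $x$. Each cluster of $e$ coinciding points has local monodromy conjugate to $\delta_e$. The boundary loop represents $\alpha$. In families, the boundary loop may vary in a contractible set.

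\begin{lemma}\label{local}
There is exactly one morphism between any two objects of $\M(\delta_e)$. If $W$ is a product of distinct letters in increasing order, then $M(W)$ is trivial.
\end{lemma}

\begin{proof}
The stabiliser of $(\s_1,\dots,\s_{e-1})$ is generated by the $t_k^3$ and the $a_{kl}^2$ with $l-k\geq2$, see \cite{CW} and \cite[Section~3]{L}. Transitivity is a case of Proposition~\ref{unique}, whose proof does not use this lemma. A word $W$ as in the statement is a product of words $\delta_e$ on disjoint sets of strands. Modulo squares, the letters of different factors move independently.
\end{proof}

A \emph{scheme} for a braided surface consists of small discs around the singular values, a distinguished system of paths to them, and a factorisation of the local monodromy of each cluster. It determines an object of $\M(\alpha)$. By Lemma~\ref{local}, any two schemes are related by a canonical morphism, and the same holds for a scheme and its refinements on nearby surfaces. Thus a path of braided surfaces determines a morphism, which depends only on its homotopy class.

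Conversely, call a family \emph{standard} if it is smooth and every cluster is a nonsingular holomorphic curve near its singular value. Configuration spaces of the plane are aspherical. Therefore the standard surfaces with prescribed simple singular values and prescribed monodromy form a weakly contractible space, and every morphism is realised by a standard path. The relations of Definition~1 are realised by standard discs: two singular values pass through each other, or the surface is locally $y^3+\lambda y=x$. So a standard loop with trivial morphism bounds a standard disc.

\begin{lemma}\label{moves}
Let $W$ and $W'$ be related by a move from {\rm(P3)}. Then $\iota_W$ defines an isomorphism $\sB(W)\to M(W)$ if and only if $\iota_{W'}$ does.
\end{lemma}

\begin{proof}
We give an isomorphism $M(W)\cong M(W')$ under which the bricks obey the formulas of (P3). The exchange of two commuting letters changes the arcs of bricks at most by a square.

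For the second move, conjugation by $\s_i$ identifies $\M(V\s_i)$ with $\M(\s_iV)$. Then move the last point to the front, along a path below all the arcs of bricks. This leads to the word $\s_iV$. The new brick is the lower arc between the first and last points of column $i$, which is $s_k\cdots s_2s_1s_2^{-1}\cdots s_k^{-1}$.

For the third move, call the last three points $q,m,r$, and let $p$ be the previous point of column $i$. Move $q$ above $m$ and $r$ to the end. This leads to $V\s_{i+1}\s_i\s_{i+1}$, and lower arcs not ending at $q$ are unchanged. The new last brick of column $i$ is $a_{pr}=s_ks_{k-1}s_k^{-1}$. The new last brick of column $i+1$ is an arc from $q$ that passes above $m$ and $r$, turns around $r$ and ends at $m$. This is the image of the lower arc from $q$ to $r$ under $a_{mr}^{\pm3}$. So it represents $s_k$.
\end{proof}

\section{Transverse isotopy invariance}

A transverse isotopy extends to a contact isotopy, and hence to a Hamiltonian isotopy of $\C^2$ that is conical outside a compact set. So the homotopy type of $\Sy(\Lambda)$ depends only on the transverse isotopy class of $\Lambda$. The next statement is a version for families of arguments in \cite{BO} and \cite[\S4]{KK}.

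\begin{proposition}\label{sympl}
For every braid $\alpha$, the groupoid $\M(\alpha)$ is equivalent to the fundamental groupoid of $\Sy(\hat\alpha)$.
\end{proposition}

\begin{proof}
Write $\omega=\omega_x+\omega_y$. Let $y_k(\theta)$ be a smooth loop representing $\alpha$. For small $\eta$, the cone
\[
C_\eta=\{(\varrho e^{i\theta},\,\eta\varrho\, y_k(\theta))\}
\]
is the cone over a transverse representative of $\hat\alpha$. We allow $\eta$ to vary in an interval $(0,\eta_0]$. A standard surface, extended by the cone, becomes symplectic when $y$ is multiplied by a small $\eta$. This defines a functor $I$ from $\M(\alpha)$ to the fundamental groupoid.

Now take a compact family $S_\tau$ in $\Sy(\hat\alpha)$. Choose $\omega$-tame almost complex structures $J_\tau$ for which $S_\tau$ is holomorphic. Outside a compact set we require that $J_\tau$ is standard away from a thin cone around $C_\eta$, and that the vertical planes are holomorphic. Such structures form a contractible space.

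Cut off $J_\tau$ for large $|x|$, and compactify to $S^2\times S^2$ with factors of equal large area. By Gromov's theorem \cite{Gr}, \cite[Chapter~9]{MS}, the holomorphic spheres in the vertical class form a fibration. Its leaves are vertical for large $|x|$. Near $y=\infty$ they are graphs $x=\mathrm{const}+O(1/y)$, which we straighten by a cutoff. Thus there are compactly supported diffeomorphisms $\Psi_\tau$ of $\C^2$ that carry the vertical planes to symplectic planes, and these agree with the leaves near $S_\tau$. The $\Psi_\tau$ are unique up to a contractible choice.

Put $T_\tau=\Psi_\tau^{-1}S_\tau$. The projection $x$ is quasiregular on $T_\tau$, so it is a branched covering. Near a critical point, $T_\tau$ is a graph over $y$. Hence $T_\tau$ is a braided surface. This defines a functor in the opposite direction. On the image of $I$ we can take the leaves to be vertical, so the functor is left inverse to $I$.

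It remains to deform a path $S_\tau$ with endpoints in the image of $I$ into that image. The same argument then applies to a single surface. Take $\Psi_\tau$ to be the identity at the endpoints, and consider the forms
\[
(1-s)\Psi_\tau^*\omega+s\,\omega+K\omega_x .
\]
They are positive on vertical planes. They are symplectic, and positive on $T_\tau$, if $s=0$ and $K\geq0$, and also if $s\in[0,1]$ and $K$ is large. After multiplying $x$ by $\sqrt{1+K}$ they equal $\omega$ outside a compact set.

Apply Moser's argument, first increasing $K$ and then $s$. It deforms $S_\tau$ into $\phi_\tau(T'_\tau)$, where $T'_\tau$ is the rescaled $T_\tau$ and $\phi_\tau$ is a loop of compactly supported symplectomorphisms of $\C^2$. This loop is contractible~\cite{Gr}. Finally, degenerate vertical tangencies occur in codimension two. So, as in \cite[\S4]{KK}, a generic path $T'_\tau$ has only simple tangencies, and these can be straightened to the holomorphic model. The result is a rescaled standard path.
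\end{proof}

\section{Curves with boundary on lines}

Fix $\kappa\in\{0,1\}$ and a positive word $W$ with a distinguished square $\s_i\s_i$, the \emph{clasp}. We study surfaces with boundary $W\Delta^{-\kappa}$, where $\Delta$ is the half twist.

\subsection*{Boundary conditions}
Choose $\ell_1<\dots<\ell_n$ with $\ell_1+\ell_n=0$, and put $w_j=\ell_{j+1}-\ell_j$. All $w_j$ equal $1$, except that for $\kappa=0$ the width $w=w_i\le 1$ will be chosen small. Near $\partial D$ put $z=x^{\kappa/2}y$, with the cut at the base point.

Place one \emph{puncture} $x_c$ on $\partial D$ for each letter of $W$, in order. Near a boundary point $x_*$ we use the half-plane coordinate $\xi=-i\log(x/x_*)$. Let $U(\varrho)$ be the half-disc of radius $\varrho$ around a fixed point at the clasp. Fix $r_0$ so that $U(100r_0)$ contains no other puncture and misses the disc $|x|\leq 1/2$. The two punctures of the clasp will vary in $(-2d_0,2d_0)$, where $d_0\le r_0/10$.

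We consider maps $a\colon D\setminus\{x_c\}\to\Sym^n\C$ that satisfy two conditions.
\begin{itemize}
\item Over $\partial D$, the $n$ values of $\re z$ are $\ell_1,\dots,\ell_n$.
\item Near a puncture with letter $\s_j$, the sheets are holomorphic. Two of them have the form $\pm\frac{w_j}{\pi i}\log\xi+O(1)$ and exchange the lines $\ell_j$ and $\ell_{j+1}$. The others are bounded.
\end{itemize}
The boundary loop, pushed slightly inwards, then represents $W\Delta^{-\kappa}$ and varies in a contractible set.

Let $f$ be half the difference of the two unbounded sheets at $x_c$. The function $H=-i\cos(\pi f/w_j)$ is real on the boundary and has a simple pole at $x_c$. Let $\epsilon_c>0$ be its residue.

\subsection*{The equation}
The lines $\re z=(\ell_j+\ell_{j+1})/2$ are the \emph{middle lines}. A smooth compactly supported function $\nu$ on $D\times\C$ is \emph{admissible} if it vanishes over $|x|\leq1/2$, over a neighbourhood of the punctures, and, over a collar of $\partial D$, near the middle lines. Let $L$ bound $|\nu|$ and $|\nu_y|+|\nu_{\bar y}|$.

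The standard families of Section~3 can be chosen to satisfy the boundary conditions and to have constant sheets over $|x|\le1/2$. Such a family solves $\dbar y_k=\nu_\tau(x,y_k)$, where $\dbar=\partial/\partial\bar x$, and where $\nu_\tau$ is admissible and locally constant in $y$ near the sheets.

This equation is not smooth in the coefficients $a_k$ of $\prod(y-y_k)$, so we modify it where sheets are close. Take $2n+1$ square grids $G_s$ of mesh $r$, obtained from each other by equally spaced diagonal shifts. Any $n$ points have distance at least $cr$ from one of them. The function
\[
r^3\int_{G_s}\Big|\sum_k(y-y_k)^{-2}\Big|^2|dy|
\]
is smooth in the coefficients where it is finite. An upper bound for it is equivalent to a lower bound for $\operatorname{dist}(a,G_s)/r$.

Cutoffs of these functions give a partition of unity $\lambda_s$ on $\Sym^n\C$. It is smooth in the coefficients and satisfies $|\partial\lambda_s/\partial y_k|\le C/r$. Moreover $\lambda_s$ vanishes unless all points have distance at least $c'r$ from $G_s$.

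Let $c_s(y)$ be the centre of the square of $G_s$ that contains $y$. Let $\dis$ be the discriminant. Let $\chi$ be a cutoff function of $|\dis|$ that equals $1$ for $|\dis|\le\delta$ and $0$ for $|\dis|\ge2\delta$. Our equation is
\begin{equation}\label{eq}
\dbar y_k=B_k:=(1-\chi)\,\nu(x,y_k)+\chi\sum_s\lambda_s(a)\,\nu(x,c_s(y_k)).
\end{equation}
We always take $r$ small in terms of $\delta$, of the given families, and of a bound for the $y_k$ over the support of $\nu$. Then the following holds.

\begin{enumerate}
\item[(E1)] The equation is smooth in the coefficients. Near a singular value, $B_k$ is the same for all sheets of a cluster. So each cluster becomes a holomorphic curve when its centre of mass is subtracted.
\item[(E2)] We have $|B_k|\le L$ and $|B_k-B_l|\le CL|y_k-y_l|$. In particular $|\dbar\dis|\le CL|\dis|$.
\item[(E3)] Let $E$ be the set of $x$ in the projection of the support of $\nu$ at which $|\dis|<2\delta$. Outside $E$ we have $B_k=\nu(x,y_k)$. On $E$, all derivatives of $B_k$ with respect to the $y_l,\bar y_l$ are bounded by $C(1+L)$.
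\item[(E4)] The given standard families solve \eqref{eq}.
\end{enumerate}
For (E3), note that the two expressions interpolated in \eqref{eq} differ by $O(Lr)$, and that $\sum_s d\lambda_s=0$.

A solution has finitely many singular values. Its normalisation $\Sigma$ is a branched cover of $D$, on which we use the metric pulled back from $D$. The solution is \emph{smooth} if the curves in (E1) are nonsingular. It is then a braided surface.

\subsection*{Estimates}
Choose a weight $\chi_0\colon D\to[0,1]$. It vanishes on $|x|\le1/4$ and on half-discs around the punctures. It equals $1$ outside slightly larger discs and half-discs, on a neighbourhood of which $\nu=0$. It also equals $1$ on $U(4r_0)\setminus U(2r_0)$. Put
\[
\rho_0(a)=\int_D\chi_0\,R(a),\qquad R(a)=\Big(1+\sum_k|a_k|^{2\,n!/k}\Big)^{1/(2\,n!)}.
\]
The function $R$ is smooth and comparable to $1+\max|y_k|$, and $|\partial R/\partial y_k|\le C$.

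Sobolev's inequality holds on $\Sigma$ with a constant depending only on $n$: apply the planar inequality to the fibrewise maximum of a function. Now $|\dbar z|\le L$, and $\re z$ is locally constant on $\partial\Sigma$. So $\re z$ and $\im z$ are weak solutions of equations $\nabla^2v=\operatorname{div}X$ with $|X|\le CL$, under Dirichlet and natural boundary conditions respectively. In the interior the same holds for $y$. Caccioppoli's inequality and Moser's supremum bound give
\begin{equation}\label{moser}
\sup|y|+\|\nabla y\|_{L^2}\le C(1+L+\rho_0)
\end{equation}
over compact subsets of the interior of $\{\chi_0=1\}$ in $D$, with $C$ independent of $\Sigma$ and $w$. Where $\nu=0$, the term $L$ is not needed.

Inside the omitted discs and half-discs we use the maximum principle. After reflection it bounds $|\im z|$ by $C(1+L+\rho_0)+C\sum_c|\log|x-x_c||$, and it bounds $\re z$.

We also use the following \emph{separation principle}. Consider a half-disc over which $z$ is holomorphic near a middle line, and which contains no puncture of the corresponding column. If the curve avoids that line over the semicircle, then it avoids it over the half-disc. Indeed, $\im z$ increases strictly along the oriented level set of $\re z$. So the level set has no compact component in the interior.

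Call a smooth solution \emph{split} if there is a half-disc, centred between the two punctures of the clasp and containing them, with the following two properties. Over it, the two sheets of the clasp are separated from the other sheets by middle lines, and the other sheets are distinct. It contains at least one singular value. Let $e^{-t}$ be the distance between the two punctures.

\begin{lemma}\label{clasp}
There are constants $C_*$, depending only on $n$ and $r_0$, and $C(w)$ with the following property. If $\nu=0$ over $U(4r_0)$ and $t\geq C_*(1+\rho_0)+C(w)$, then every smooth solution is split.
\end{lemma}

\begin{proof}
By \eqref{moser} there is a semicircle of radius about $3r_0$ over which both $|z|$ and the length of the image of $z$ are at most $C(1+\rho_0)$. Let $S$ be the continuous function that vanishes on $[\ell_i,\ell_{i+1}]$, has slope $1$ on the rest of $[\ell_1-1,\ell_n+1]$, and is constant elsewhere. Over the half-disc, Stokes' theorem gives
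\[
\int S'(\re z)\,|\partial z|^2=\oint S(\re z)\,d\im z\le C(1+\rho_0).
\]
Here the two strands of the clasp contribute nothing along the diameter. Each other strand contributes a bounded multiple of the difference of its end values.

Consider the middle lines other than that of column $i$, together with the lines $\re z=\ell_1-\frac12$ and $\re z=\ell_n+\frac12$. Suppose that the curve meets one of them over the semicircle of radius $\varrho$. Then the image of $z$ has length at least $\frac12$ in the region $S'=1$. So that semicircle contributes at least $c\,d\varrho/\varrho$ to the integral.

Hence these lines are avoided for some $\varrho\ge e^{-C(1+\rho_0)}$. By the separation principle they are avoided over the whole half-disc of radius $\varrho$.

Suppose that this half-disc contains no singular value. Then half the difference of the two sheets is a holomorphic function $f$ with $|\re f|\le1$. On the diameter, $\re f=-w/2$ between the punctures and $\re f=w/2$ elsewhere. On the semicircle of radius $\varrho'=\sqrt{\varrho e^{-t}}$ we therefore have
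\[
\re f=w/2+O(e^{-t}/\varrho')+O(\varrho'/\varrho)>0 .
\]
So the two sheets form the braid $\s_i^2$ along the boundary of the smaller half-disc. This is impossible without a singular value.
\end{proof}

\begin{lemma}\label{compact}
Consider solutions with $\rho_0\le K$. Let the punctures vary in a compact set of positions, and let $\nu$ vary in a set that is admissible with uniform constants.
\begin{enumerate}
\item Over a fixed neighbourhood of $\partial D$ the sheets are distinct, apart from at most one simple branch point near each puncture.
\item Every sequence has a subsequence that converges uniformly away from the punctures. At each puncture, one of two cases occurs. Either $\epsilon_c$ has a positive limit, and there is no branch point nearby. Or $\epsilon_c\to0$, a branch point tends to $x_c$, and the sheets of the limit are distinct and holomorphic at $x_c$.
\item The area of $E$ tends to $0$ with $\delta$, uniformly.
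\end{enumerate}
\end{lemma}

\begin{proof}
In the interior, the $a_k$ and $\dbar a_k$ are bounded. Around a boundary point that is not a puncture, the energy bound and the length--area method give a semicircle, of radius bounded below, whose lifts have short images. By the separation principle the sheets are distinct over the half-disc. Each solves $|\dbar z|\le L$ with constant real part on the boundary. This gives convergence away from the punctures.

At a puncture, the first part of the proof of Lemma~\ref{clasp} separates the two unbounded sheets from the others over a half-disc of radius bounded below. By reflection, the other sheets, the sum of the two sheets, and $\xi H$ are bounded holomorphic functions on a disc. So they form normal families. Write $H=\epsilon_c/\xi+H_0$, where $H_0(0)$ is real. The two sheets meet only where $H=-i$. This equation has no solution near $0$ if $\epsilon_c$ is bounded below, and one simple solution, tending to $0$, if $\epsilon_c\to0$. This proves (1) and (2).

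By (E2) and the similarity principle, any limit of discriminants has isolated zeros. This proves (3).
\end{proof}

\section{Deformation towards the clasp}

We begin with an estimate that does not depend on the covering $\Sigma$.

\begin{lemma}\label{energy}
Let $\Sigma\to D$ be a branched cover of degree $n$. Let $Q=x$, or $Q=x(x-x_0)(1-\bar x_0x)$ with $x_0\in D$. Let $\varphi$ be a function on $\Sigma$ with $|\dbar\varphi|\le L|\varphi|+G$. Suppose that $\psi=Q\varphi^2$ is of class $W^{1,p}$ for some $p>2$, that it is real on $\partial\Sigma$, and that $\psi/x$ is holomorphic over $|x|<1/4$. Then, for all $q<\infty$,
\[
\|\psi\|_{L^q}^{1/2}\le C(n,L,q)\,\|G\|_{L^2}.
\]
\end{lemma}

\begin{proof}
By scaling it suffices to bound $\|\psi\|_{L^q}$ when $\|G\|_{L^2}\le1$. The map $\psi$ has compact image and sends $\partial\Sigma$ to $\R$. So it has degree zero over both half-planes. Pulling back the area form with density $|\psi|^{-2}$ on $\{|\psi|>1\}$, we obtain
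\[
\int_{|\psi|>1}|\partial\psi/\psi|^2=\int_{|\psi|>1}|\dbar\psi/\psi|^2\le\int_\Sigma(2L+4G)^2 .
\]
Let $m$ be the fibrewise maximum of $\log^+|\psi|$. It follows that $\|\nabla m\|_{L^2(D)}\le C(n,L)$.

Let $\bar m$ be the mean of $m$. The fibrewise maximum of $\log|\psi/x|$ is subharmonic on $|x|<1/4$. So $m$ vanishes on a disc $|x|\le e^{-C(1+\bar m)}$. Integration along rays gives $\bar m\le C\|\nabla m\|_{L^2}\sqrt{1+\bar m}$, so $\bar m$ is bounded. Trudinger's inequality now bounds $\int_De^{qm}$.
\end{proof}

The next lemma is a consequence of stratified Morse theory. Let $Z$ be a manifold. Let $\mathcal D\subset Z$ be locally the preimage of a complex hypersurface under a submersion to $\C^m$, with the Whitney stratification induced by the canonical one. Codimensions are counted over $\C$.

\begin{lemma}\label{morse}
Let $h$ be a function on $Z$ that has $0$ as a regular value on every stratum. Let $g$ be a stratified Morse function on $\{h\le0\}$, with $\{h\le0,\ a\le g\le b\}$ compact. Suppose that, in this compact set, no point of a stratum of codimension at most $k$ is critical for the restriction of $g+\mu h$ to that stratum, for any $\mu\ge0$ with $\mu h=0$ at the point. Then the pair
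\[
\big(\{h\le0,\,g\le b\}\setminus\mathcal D,\ \{h\le0,\,g\le a\}\setminus\mathcal D\big)
\]
is $k$-connected.
\end{lemma}

\begin{proof}
The Morse data at a critical point are the product of tangential and normal data \cite[Part~I]{GM}. At boundary points with $\mu<0$, a half-line factor makes them trivial. Every other critical point lies on a stratum of codimension $c>k$. The normal data of the complement of a complex hypersurface are then $(c-1)$-connected, by the local Lefschetz theorem \cite{HL}, \cite[Part~II]{GM}.
\end{proof}

We deform in two stages, each with a time parameter $t$.

In \emph{Stage~I} the punctures are fixed, and $\nu=\vartheta(t)\nu_\tau$. Here $\tau$ ranges over a closed manifold, and $\vartheta$ is a fixed cutoff that equals $1$ for $t\le0$ and $0$ for $t\geq1/2$.

In \emph{Stage~II} we have $\nu=0$, and $\chi_0$ vanishes on $U(r_0)$. The parameters are the positions $\xi_1<\xi_2$ of the two punctures of the clasp, and $t=-\log(\xi_2-\xi_1)$.

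In both stages we add to $\nu$ a small auxiliary term $\sum\lambda'_j\nu_j$. It is supported over a fixed interior disc $O$ that misses $U(100r_0)$ and $|x|\le 1/2$. Put
\[
\rho=\rho_0+\eta\sum_c\sqrt{1+\log^2\epsilon_c}+|\lambda'|^2/\eta'+v(\xi_1)+v(-\xi_2).
\]
Here $v\ge0$ is smooth and non-increasing, vanishes on $[-d_0,\infty)$, and tends to $\infty$ at $-2d_0$. A \emph{cone} of slope $A$ is a set of solutions of the form
\[
\{\rho\le K_0+A(t-t_0),\ t\geq t_0-1\}.
\]

\begin{proposition}\label{push}
Put $k=2$ if $\kappa=0$, and $k=0$ if $\kappa=1$. In Stage~I, let $A$ be large in terms of $n$ and $L$. In Stage~II, let $A=1/(2C_*)$, and let $w$ (if $\kappa=0$) or $d_0$ (if $\kappa=1$) be small in terms of $n$ and $r_0$.

Given $K_0,t_0,T$, one can choose $\delta,r,\eta,\nu_j,\eta'$, with $\eta$ arbitrarily small, so that the following holds. Let a finite complex $Y$ of dimension at most $k$ be mapped to the smooth solutions of the cone with $t\ge t_0$, and let a subcomplex $Y_0$ be mapped to $t\geq T+1$. Then the map can be deformed relative to $Y_0$ into $t\geq T$, through smooth solutions in the cone with constant $K_0+1$.

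The choices can be made for finitely many cones at once.
\end{proposition}

\begin{proof}
Only the range $t\le T+1$ matters, and there $\rho\le K$ for some $K$. We fix $\delta$ and $r$ as required in Step~3, then $\eta$ as required in Step~4, and then the auxiliary terms. Each choice only has to be small enough or ample enough, which gives the last assertion.

\emph{Step 1: the space of solutions.}
Near a solution we use as coordinates the coefficients in the interior, and the sheets minus their logarithmic terms near $\partial D$. In the class $W^{1,p}$, equation \eqref{eq} is then a smooth Fredholm problem. By Lemma~\ref{compact}, the part of the cone with $\lambda'=0$ is compact.

Restrict the linearised operator to variations that vanish to a given order over the singular values. By unique continuation, a nonzero element of its cokernel does not vanish on any open set. It therefore pairs nontrivially with a perturbation of $\nu$ near a point of $O$ where $|\dis|>2\delta$.

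So for finitely many $\nu_j$ and small $\eta'$, the cone lies in a manifold $Z$ of solutions on which finite jets at the singular points vary freely. By (E1), $Z$ maps locally by a submersion to the product of the versal bases of the singularities. The set $\mathcal D$ of singular solutions is the preimage of the discriminant. The strata of codimension at most $2$ consist of curves that are smooth, or have one node, two nodes, or one cusp.

Let $h=\rho-K_0'-A(t-t_0)$, where $K_0'\in[K_0,K_0+1]$ is generic. The parameters and the integrals of the $a_k$ against test functions on $O$ immerse $Z$. So we can add to $-t$ an arbitrarily small combination $g_1$ of them to obtain a stratified Morse function $g$. At a point forbidden by Lemma~\ref{morse}, the function
\begin{equation}\label{crit}
t-\theta\rho-\theta'g_1,\qquad 0\le\theta<1/A,\quad 0<\theta'\le1,
\end{equation}
is critical on a stratum of codimension at most $k$. We show that there is no such point once $\eta$, $g_1$ and the auxiliary terms are small. Suppose there is a sequence of such points along which all three tend to $0$. We may assume that it converges as in Lemma~\ref{compact}.

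\emph{Step 2: the multiplier.}
Describe a variation of the curve by $u=\delta y$ at fixed $x$. It is tangent to the stratum exactly if $u\,dx$ is regular on $\Sigma$, and vanishes at the cusp if there is one. On the boundary, $x^{\kappa/2}u$ is imaginary. We regard $u$ as a section of the direct image bundle on $D$. The linearised operator acts on these sections, because the variation of $B_k$ is constant on clusters.

By Lagrange's rule there is a function $\varphi$ on $\Sigma$ such that the differential of \eqref{crit} equals
\begin{equation}\label{lagr}
\re\int_\Sigma\varphi\,(\dbar u-\delta B)
\end{equation}
for all such $u$ and all variations of the parameters. Integration by parts and elliptic regularity show the following.
\begin{itemize}
\item The function $\varphi$ is bounded, except for at most a simple pole at the cusp and simple poles at the punctures. The latter lie on the two unbounded sheets and have opposite residues of size $O(\eta)$.
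\item The function $x^{1-\kappa/2}\varphi$ is real on $\partial\Sigma$.
\item The function $\varphi$ is holomorphic where $\nu$ and $\chi_0$ vanish. By (E3), with $L$ enlarged by $1$, it satisfies
\[
|\dbar\varphi|\le L|\varphi|+CL\,1_E\sum_l|\varphi_l|+C/A+o(1).
\]
Here the $\varphi_l$ are its values on the sheets.
\end{itemize}
Put $Q=x$ if $\kappa=1$. If $\kappa=0$, put $Q=x(x-x_0)(1-\bar x_0x)$, where $x_0$ is the position of the cusp, or $0$ if there is none. Then $\psi=Q\varphi^2$ is real on the boundary, and its only poles are at the punctures.

\emph{Step 3: the estimate.}
Choose a small fixed half-annulus around each puncture, over which all curves of the sequence are unramified. Let $M$ be the maximum of $|\varphi|$ over their middle semicircles. We claim that, on each sheet over the inner part of the half-annulus, $\varphi$ is within $o(1)(1+M)$ of a function that is holomorphic on the half-disc and satisfies the same boundary condition.

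This is clear for the bounded sheets and for the sum over the other two. For their difference it is clear if there is no branch point nearby, since the residues are $O(\eta)$. If a branch point $\xi'$ tends to the puncture, then reflection shows that the difference is a holomorphic function times
\[
\sqrt{(\xi-\xi')(\xi-\bar\xi')}\big/\xi .
\]
This factor tends to $\pm1$ on the half-annulus, which proves the claim.

Replace the part of $\Sigma$ over each small half-disc by $n$ disjoint half-discs. Pass to the holomorphic approximations by a cutoff in the inner part of the half-annulus. Lemma~\ref{energy} applies to the result and gives
\[
\|\psi\|_{L^q}^{1/2}\le C(n,L,q)\Big(1/A+\Big\|1_E\sum_l|\varphi_l|\Big\|_{L^2}+o(1)(1+M)\Big).
\]
By Lemma~\ref{compact}(1), $x_0$ stays away from $\partial D$. So the norm of $Q^{-1/2}$ in $L^{7/2}(|x|\geq1/2)$ is bounded in terms of the cone. For large $q$, H\"older's inequality bounds the middle term by $|E|^{1/6}\|\psi\|_{L^q}^{1/2}$ times a constant independent of $\delta$.

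By Lemma~\ref{compact}(3), we can fix $\delta$ so that this term is absorbed on the left. The mean value inequality bounds $M$ by a multiple of $\|\psi\|_{L^q}^{1/2}$, so the last term is absorbed too. We conclude that
\begin{equation}\label{est}
\|\psi\|_{L^q}^{1/2}\le C(n,L,q)/A+o(1),
\end{equation}
with a constant that does not depend on the cone or on $w$.

\emph{Step 4: the contradiction.}
For $\kappa=0$ and $|x|\geq1/2$ we have $|Q|\geq\frac12|x-x_0|^2$. So, for either value of $\kappa$, the norm of $Q^{-1/2}$ in $L^{3/2}(|x|\geq1/2)$ is bounded by an absolute constant. In Stage~I, vary $t$ alone in \eqref{lagr}. By \eqref{est},
\[
1-o(1)\le CL\int_{|x|\geq1/2}|\varphi|\le C(n,L)/A+o(1).
\]
This is false for large $A$.

In Stage~II we have $L\le2$. Over $U(r_0)$ the modified $\psi$ is real on the boundary and satisfies $\dbar\psi=o(1)$. So the supremum bound and \eqref{est} give $|\psi|^{1/2}\le C/A+o(1)$ over $U(r_0/2)$. One of the two punctures, say $x_c$, has distance at least $e^{-t}/3$ from $x_0$. There the modified multiplier satisfies
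\[
|\varphi|\le Ce^t/A+o(1)\quad(\kappa=0),\qquad |\varphi|\le C/A+o(1)\quad(\kappa=1).
\]

Move this puncture by translating the solution in the coordinate $\xi$, and cut off the translation in the half-annulus. This changes neither $\rho_0$ nor $\epsilon_c$. The derivatives of $t$ and of $-\theta v$ have the same sign. So the derivative of \eqref{crit} has absolute value at least $e^t-o(1)$.

On the other hand, by Stokes' theorem \eqref{lagr} becomes a constant multiple of the real part of $\int x^{1-\kappa/2}\varphi\,dz$ over the semicircle. We evaluate this in the limit by reflection and the residue theorem. The only possible residues are the $\pm w/\pi i$ of $dz$ on the two unbounded sheets. Hence
\[
e^t\le Cwe^t/A\quad(\kappa=0),\qquad e^t\le C/A\quad(\kappa=1).
\]
The first inequality is false for small $w$, and the second for small $d_0$.

So Lemma~\ref{morse} applies, with $a=-T-\frac12$ and $b=-t_0+\frac12$.
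\end{proof}

\section{Conclusion}

We fix $w$ and $d_0$ as in Proposition~\ref{push}. We run Stage~I up to $T=1$, forget $\tau$, and then run Stage~II with a smaller weight $\chi_0$. The slopes do not depend on $\delta$, so all the cones can be chosen before the equation.

In Stage~II we have $\rho_0\le K_0+1+(t-t_0)/(2C_*)$. By Lemma~\ref{clasp}, all smooth solutions of the cone are therefore split for large $t$.

\begin{proposition}\label{unique}
If $\alpha\Delta$ is a positive braid, then any two factorisations of $\alpha$ are Hurwitz equivalent.
\end{proposition}

\begin{proof}
We use induction on the length of $\alpha\Delta$. If it is at most the length of $\Delta$, then every factorisation is empty. Otherwise $\alpha\Delta$ is not a permutation braid, so it is represented by a positive word $W=X\s_i\s_iX'$.

Take $\kappa=1$. Realise a given factorisation by a standard surface, and deform it through smooth solutions to a split one. By (E1) the clusters are nonsingular holomorphic curves. Their generic holomorphic perturbations form a connected set, so the Hurwitz class is defined and constant along the deformation.

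In the split solution, join a singular value of the half-disc to the boundary inside the half-disc. This shows that the factorisation is equivalent to one that begins with $X\s_iX^{-1}$. The remaining factors form a factorisation of $X\s_iX'\Delta^{-1}$, which is unique up to equivalence by induction.
\end{proof}

In view of Propositions~\ref{sympl} and~\ref{unique}, Theorem~2 follows once we show that $\iota_W$ defines an isomorphism $\sB(W)\to M(W)$. We use induction on the length of $W$.

The moves of (P3) transform every positive word into one that ends with a square, or into a product of distinct letters in increasing order. Indeed, suppose no square can be produced. Then every subword is reduced, and $\s_{n-1}$ can be made to occur at most once and moved to the end. Rewrite the rest so that $\s_{n-2}$ occurs at most once. Move the letters following it past $\s_{n-1}$ and to the front, and continue.

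By Lemmas~\ref{local} and~\ref{moves} and by (P1), we may therefore assume that $W=V\s\s$ with $\s=\s_i$. Put $\Gamma=\sB(W)$. By (P2) and induction, $\iota=\iota_W$ is a homomorphism, and we have a homomorphism $M(V\s)\cong\sB(V\s)\to\Gamma$. Moreover, $M(V)$ is generated by bricks, so its image in $\Gamma$ commutes with $s$.

\subsection*{Holonomy of split surfaces}
By Proposition~\ref{unique}, we can choose a morphism from the word $V\s$ to each object of $\M(V\s)$. For objects that end in $\s$, we choose one that comes from $\M(V)$. This gives a functor $\Phi\colon\M(V\s)\to\Gamma$.

For $j\geq1$, we extend $\Phi$ to the groupoid $\M(V\s^{2-j})\times B_j$ of factorisations of $W$ that end in $j$ letters $\s$. Morphisms that fix the last point belong to $\M(V\s)$, where $\Phi$ is already defined. For $j\ge2$, we send the last generator $t_{j-1}$ of $B_j$ to $s$. It commutes with the images of $\M(V\s^{2-j})$ and of $t_1,\dots,t_{j-3}$, since these come from $M(V)$.

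For $j\geq3$ we must also check the braid relation with $t_{j-2}$. In this case $V\s^{-1}$ has a factorisation, so $V$ has a factorisation containing $\s$. Equivalent factorisations generate the same subgroup, so $\s$ occurs in the word $V$.

Move the last $\s$ of $V$ to the end, below the later letters. This gives a factorisation $F_0\s$ of $V$, for which the last exchange in $F_0\s\s$ is the brick $s'$. By Proposition~\ref{unique}, every factorisation of $V\s^{-1}$ is equivalent to $F_0$. Hence $\Phi(t_{j-2})$ is conjugate to $s'$ by an element of the image of $M(V)$, and the braid relation holds.

The functors for different $j$ agree where both are defined. The composite $\iota\Phi$ is the natural functor to $M(W)$.

Now take $\kappa=0$, with the base point just after the clasp. For a split solution, choose a half-disc as in the definition, with no singular value on its semicircle, and a scheme adapted to it. All singular values in the half-disc have monodromy $\s$. So we obtain an object of $\M(V\s^{2-j})\times B_j$ with $j\geq1$.

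Such a choice persists under small deformations. Any finitely many half-discs are nested, so the corresponding choices can be compared in the groupoid of the largest one. Thus a loop of split solutions has a \emph{holonomy} in $\Gamma$. It is invariant under homotopies through split solutions, and $\iota$ maps it to the morphism of the loop.

\subsection*{Loops with a small clasp}
Place the punctures of the clasp at $\xi=\pm d$. Over $U(50r_0)$ use the model \eqref{model}, centred between $\ell_i$ and $\ell_{i+1}$, with $\epsilon_1=\epsilon_2=5r_0$. Take the other sheets constant. Cut off $H$ inside $U(100r_0)$, and complete by a standard surface for $V$. This gives a base surface with factorisation $V\s\s$, whose last letter is the branch point closest to the clasp. The other branch point of the model lies outside $U(5r_0)$.

Each brick of $V\s$ is realised by a standard loop that is constant over $U(5r_0)$. Outside this half-disc, the loop can be chosen to depend smoothly on $d$, up to $d=0$. The brick $s$ is realised as in Section~2: decrease $\epsilon_1=\epsilon_2$ to $2d$, encircle $(d,d)$, and return.

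Thus every element $\gamma\in\Gamma$ is the holonomy of a loop of solutions with $\nu=0$ over $U(4r_0)$, for which $L$ and $\rho_0$ are bounded independently of $d$. The slope in Stage~I depends only on $n$ and $L$. By Lemma~\ref{clasp}, we can therefore fix $d$ so small that the cones of both stages starting from this loop contain only split smooth solutions. We call them the \emph{small cones}.

\subsection*{End of the proof}
Suppose that $\iota(\gamma)=1$. Then the loop bounds a standard disc. The double of this disc serves as parameter space for two \emph{large cones}, one for each stage, which contain the small ones. Choose $T$ in Stage~II so large that all smooth solutions of the large cone with $t\geq T$ are split.

In each stage we apply Proposition~\ref{push} twice. First we deform the loop into $t\geq T+1$ within the small cone. Then we deform the disc, together with the trace of this deformation, into $t\geq T$ within the large cone, relative to the boundary. In the end the original loop is contracted through split solutions. Its holonomy is therefore trivial, so $\gamma=1$.

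Finally, realise any element of $M(W)$ by a standard loop at the base surface. Apply the same argument to this loop, viewed as an interval whose endpoints stay in the small cones. It becomes homotopic to a loop of split solutions, so the element is the image under $\iota$ of a holonomy. Hence $\iota$ is an isomorphism, and Theorem~2 is proved.\qed

\end{document}
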